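# Best Polynomial Approximation in Nearly-Linear Time

Claude

*Autonomous unpublished manuscript*

## Abstract

Finding the polynomial of degree $k$ that is closest to a given function in the maximum norm is one of the oldest problems in optimization. Digital filter design is an instance of it, and closely related semidefinite programs underlie super-resolution. To our knowledge, no algorithm with logarithmic dependence on the accuracy was known to beat the exponent $3/2$, even on finite domains.

In this work, we give deterministic algorithms that use a nearly-linear number of arithmetic operations.

- On $m$ real points with separation $\delta$, a best approximation of any degree can be computed to error $\epsilon$ in time $m\cdot\mathrm{polylog}(1/(\delta\epsilon))$, although the Vandermonde matrix may be exponentially ill-conditioned.
- On an interval, or a constant number of intervals, the time is nearly linear in $k$ plus the number of pieces of the target function.
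- The atomic norm of a signal of length $2k+1$, its proximal map, and the projection onto the nonnegative trigonometric polynomials can be computed in time nearly linear in $k$.

We follow an idea that Gu, Song and Zhang used for support vector machines: replace a dense kernel by an accurate low-rank description, and run a robust interior point method on that description. The ill-conditioning is removed by solving a one-class support vector machine with the logarithmic kernel.

## 1 Introduction

The problem of best uniform approximation goes back to Chebyshev. We use a formulation that covers discrete and continuous domains.

**Definition 1.1 (Minimax approximation).** We are given a degree $k\ge1$ and pieces $E_1,\dots,E_m\subseteq[-1,1]$. Each piece is a closed interval or an isolated point of their union $E$. The pieces have disjoint interiors, and distinct endpoints are at least $\delta\in(0,1/2]$ apart. Piece $E_j$ has a weight $w_j\in[\delta,1]$ and a target polynomial $f_j$ of degree at most $D$, with $|f_j|\le1$ on $E_j$. The problem is
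$$\mathrm{OPT}=\min_{\deg p\le k}\ \max_{j\in[m]}\ \max_{x\in E_j}\ w_j|p(x)-f_j(x)|.$$
A *band* is a connected component of $E$ that is not a point, and $b$ is the number of bands.

The case $b=0$ is $\ell_\infty$ polynomial regression. The case $b=1$ is the classical problem. Linear-phase filter design usually has two or three bands [PM72].

The standard method is the exchange algorithm of Remez [Rem34]. It works well in practice, but we know of no polylogarithmic bound on its number of iterations. Interior point methods (IPMs) do have worst-case bounds. For $b=0$, a Newton step solves a bordered Hankel system, which takes nearly-linear time [BGY80]. The total is $\widetilde O(m^{3/2})$, where $\widetilde O$ hides logarithmic factors. For $b\ge1$, the problem is a semidefinite program, and the standard structured IPMs take $\widetilde O(\sqrt k)$ iterations of cost $O(k^3)$ [AV02, RV06]. Discretizing the bands costs a power of $1/\epsilon$.

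Interpolation takes nearly-linear time, so it is natural to ask whether best approximation does too. We show that it does.

**Theorem 1.2 (Minimax approximation).** For $\epsilon\in(0,1/2]$, a deterministic algorithm finds a polynomial of degree at most $k$ with error at most $\mathrm{OPT}+\epsilon$ in time
$$(m+(b+1)k)\cdot\mathrm{poly}\big(D,\log(k/(\delta\epsilon))\big).$$

Time means arithmetic operations on real numbers (Section 4). For $b=O(1)$ and polylogarithmic $D$, the bound is the size of the input and output, up to logarithmic factors.

The method also solves the basic semidefinite programs of line spectral estimation. For $c\in\mathbb C^{2k+1}$, let $P_c(\theta)=\sum_{|j|\le k}c_je^{\mathrm ij\theta}$, and put
$$\mathcal B=\{c:|P_c|\le1\text{ everywhere}\},\qquad \mathcal N=\{c:P_c\text{ is real and nonnegative}\}.$$
The *atomic norm* $\|f\|_{\mathcal A}=\max_{c\in\mathcal B}\mathrm{Re}\langle f,c\rangle$ is the least total variation of a measure with Fourier coefficients $f$. This maximization is the super-resolution program of [CF14].

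**Theorem 1.3 (Trigonometric programs).** Let $f\in\mathbb C^{2k+1}$ have $\|f\|_2\le R$, where $R\ge1$. In deterministic time $k\cdot\mathrm{polylog}(kR/\epsilon)$, we can compute:

- a point $c\in\mathcal B$ with $\mathrm{Re}\langle f,c\rangle\ge\|f\|_{\mathcal A}-\epsilon$;
- the Euclidean projection of $f$ onto $\mathcal B$, to within distance $\epsilon$;
- if $P_f$ is real, the Euclidean projection of $f$ onto $\mathcal N$, to within distance $\epsilon$.

By Moreau's decomposition, the second item gives atomic norm soft thresholding [BTR13]. The third gives the $\ell_2$-nearest sequence whose Toeplitz matrix is positive semidefinite.

Both theorems follow from one general result.

**Theorem 1.4 (Informal version of Theorem 6.2).** Suppose the unknown of a convex program is a univariate polynomial of any degree, and each constraint involves its values at a few consecutive nodes. Then the program can be solved to high accuracy in time nearly linear in the number of nodes.

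### 1.1 Related Work

**Low-rank structure in interior point methods.** Our starting point is the work of Gu, Song and Zhang [GSZ25]. They solve low-rank and low-treewidth quadratic programs in nearly-linear time, and they reach Gaussian kernel SVMs by approximating the kernel. Robust IPMs were developed in [CLS19, LSZ19]. Randomized nearly-linear time solvers for small treewidth are due to [DLY21] for linear programs and [GS22] for semidefinite programs. Section 5 is a self-contained deterministic variant of these solvers. It takes the elimination tree and the dyadic update schedule from [DLY21, LV21]. Treewidth solvers do not apply directly to Definition 1.1, whose constraint matrix is dense. Solvers that run in matrix multiplication time [CLS19, Son26] need at least quadratic time.

**Optimization over polynomials.** Semidefinite descriptions of nonnegative polynomials, and IPMs for them, appear in [Nes00, AV02, GHNV03, RV06, JNW22]. Sampling methods for Vandermonde regression [ASW13, MMM+22] are nearly linear in the number of points, but have an additional term polynomial in $k$ and $1/\epsilon$.

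**Fast Cauchy matrices.** Compressing the Cauchy matrix in Lagrange's formula is a known way to interpolate [DGR96] and to solve Vandermonde systems [Pan15]. We take the use of exponential sums for this kernel from [YR99, BM10].

**Fekete points.** The equilibrium problem with an upper bound on the measure was introduced by Rakhmanov [Rak96]; see [DS97] for external fields. Placing nodes at quantiles of an equilibrium measure is classical [ST97]. Approximate Fekete points are commonly computed by dense pivoted factorizations [SV09]. Lemma 6.4 turns the potential-theoretic approach into a nearly-linear time algorithm for arbitrary separated nodes.

## 2 Technical Overview

Section 2.1 gives the reduction to a sparse program. Sections 2.2 and 2.3 address the two obstacles to it, and Section 2.4 describes the solver.

### 2.1 General Strategy

A polynomial of degree less than $k$ is determined by its values $v_j$ on a set $S$ of $k$ nodes. At any other node,
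$$v_i=\sum_{j\in S}\frac{D_i}{D_j}\cdot\frac{v_j}{x_i-x_j},\qquad D_i=\prod_{j\in S\setminus\{i\}}(x_i-x_j).$$
This matrix can have large rank, so a global factorization as in [GSZ25] is unavailable. However, $1/t$ is close to a short sum of exponentials. The blocks on either side of the diagonal therefore have low numerical rank, and the matrix can be applied by two linear recurrences with few states. Making these states variables gives a program in which only neighboring blocks interact.

### 2.2 Interpolation Nodes: How to Remove the Condition Number

The error in the kernel is multiplied by $D_i/D_j$. For a careless choice of $S$, this ratio is exponential in $k$, and the compression is useless. A set maximizing the Vandermonde determinant would have small ratios.

We relax that maximization to a quadratic program over $0\le\mu\le1$ and $\sum_i\mu_i=k$, with the logarithmic kernel. This has the form of a one-class SVM, and the same low-rank method solves it. We round $\mu$ so that the mass of every interval changes by at most one. The potential then changes by $O(\log(1/\delta))$, which bounds the ratios by $\delta^{-O(1)}$.

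### 2.3 Intervals: How to Avoid a Fine Grid

A band can be cut into about $k$ panels, on each of which $p$ is close to a polynomial of logarithmic degree. The infinitely many constraints on a panel become small matrix inequalities in a few consecutive values of $p$.

### 2.4 The Solver: How to Take Cheap Steps

We replace each barrier by a quadratic model and follow the minimizer of their sum implicitly. When a block has moved too far, we re-center its model while keeping its current gradient. The resulting gradient error is removed gradually over later steps. A window of $2^j$ steps involves only $O(4^j)$ blocks, and a tree of small quadratic forms finds them.

## 3 Conclusion

Best uniform approximation on a finite set or a bounded number of intervals has the same arithmetic complexity as interpolation, up to logarithmic factors. Three questions remain.

**Bit complexity.** We count exact arithmetic operations and have not analyzed rounding. Is polylogarithmic precision enough?

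**Many bands.** Our algorithm uses about $k$ panels per band. Can the term $bk$ be replaced by $b+k$?

**Several variables.** The recurrences and the rounding both use the order of the line. What is the right exponent for bivariate polynomials?

**Roadmap.** Section 4 collects facts about barriers. Section 5 gives the solver. Section 6 proves the general theorem on polynomials. Section 7 derives Theorems 1.2 and 1.3.

## 4 Preliminary

### 4.1 Notation and Model

We write $[n]=\{1,\dots,n\}$ and $\|p\|_I=\max_{x\in I}|p(x)|$. Real arithmetic, comparisons and elementary functions have unit cost. Forming a polynomial from $n$ roots, evaluating it at $n$ points, and interpolating at $n$ points each take $O(n\log^2n)$ operations [GG13, Chapter 10]. All constants in $O(\cdot)$ and $\mathrm{poly}(\cdot)$ are absolute unless stated otherwise.

### 4.2 Self-Concordant Barriers

For a barrier $\phi$, let $\|u\|_a=(u^\top\nabla^2\phi(a)u)^{1/2}$, and let $\|\cdot\|_a^*$ be the dual norm.

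**Lemma 4.1 ([Nes04, Sections 4.1 and 4.2]).** Let $\phi$ be a $\nu$-self-concordant barrier for a convex body $\mathcal K$, and let $a$ be an interior point.

1. If $r=\|u-a\|_a<1$, then $u$ is interior, $\|\cdot\|_u^*\le\|\cdot\|_a^*/(1-r)$, and
$$\|\nabla\phi(u)-\nabla\phi(a)-\nabla^2\phi(a)(u-a)\|_a^*\le r^2/(1-r).$$
2. $\|\nabla\phi(a)\|_a^*\le\sqrt\nu$.
3. Every $u\in\mathcal K$ satisfies $\langle\nabla\phi(a),u-a\rangle+\|u-a\|_a\le2\nu+2$.

*Proof.* Items 1 and 2 are standard. For item 3, let $a'=(a+u)/2$ and $r=\|u-a\|_a$. Theorems 4.2.4 and 4.1.7 of [Nes04] give $\langle\nabla\phi(a'),u-a'\rangle\le\nu$ and
$$\langle\nabla\phi(a')-\nabla\phi(a),a'-a\rangle\ge\frac{(r/2)^2}{1+r/2}\ge r/2-1.$$
Subtract, and use $u-a'=a'-a=(u-a)/2$. ∎

One parameter $\Lambda\ge4$ will bound all quantities that we regard as polylogarithmic.

**Definition 4.2 (Tame set).** A convex body is *$\Lambda$-tame* if:

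- its dimension is at most $\Lambda$;
- it lies between the balls of radii $2^{-\Lambda}$ and $2^{\Lambda}$ about the origin;
- it has a given $\Lambda$-self-concordant barrier whose gradient and Hessian cost at most $\Lambda$ operations.

We often cut a set out of a box by linear, convex quadratic and linear matrix inequalities. Suppose the description has size $\mathrm{poly}(\Lambda)$, its coefficients are at most $2^{\mathrm{poly}(\Lambda)}$, and a known *starting point* has slack at least $2^{-\mathrm{poly}(\Lambda)}$ in every inequality. After translating that point to the origin, the sum of the logarithmic barriers makes the set $\mathrm{poly}(\Lambda)$-tame. This remains true if some of the translated coordinates must also lie in a tame set.

## 5 Algorithm for Path Programs

Section 5.1 states the result. Section 5.2 defines the iterates, Section 5.3 proves their invariants, and Section 5.4 shows how to maintain them.

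### 5.1 Main Statement

**Definition 5.1 (Path program).** A *path program of size $(N,\Lambda)$* is
$$\min\ \langle c,z\rangle\quad\text{s.t.}\quad\Pi_iz\in\mathcal K_i\quad(i\in[N]),$$
where $N\le2^\Lambda$, $\|c\|_2\le2^\Lambda$, and each $\mathcal K_i$ is $\Lambda$-tame. The map $\Pi_i$ selects a set of coordinates, called *block $i$*. The blocks containing any given coordinate form a nonempty interval of $[N]$.

**Theorem 5.2.** A deterministic algorithm finds a feasible point whose objective is within $2^{-\Lambda}$ of the optimum, in time $N\cdot\mathrm{poly}(\Lambda)$.

### 5.2 Algorithm Structure

Let $\phi_i$ be the barrier of $\mathcal K_i$. For a large constant $C$, set
$$J=\lceil C\Lambda\rceil,\qquad\alpha=\frac1{64J^4},\qquad\beta=3J\alpha,\qquad\gamma=\frac{\alpha}{4\sqrt{N\Lambda}}.$$

**Objectives.** Start with $c_0=-\sum_i\Pi_i^\top\nabla\phi_i(0)$. Set $c_{\tau+1}=(1-\gamma)c_\tau$ until $\|c_\tau\|_2\le\alpha2^{-\Lambda}/4$. The next objective is $tc$ with $t=\alpha2^{-2\Lambda}/4$. Then multiply $t$ by $1+\gamma$ in each step until $t\ge N(2\Lambda+2)2^\Lambda$.

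Lemma 4.1(3) gives $\|\nabla\phi_i(0)\|_2\le(2\Lambda+2)2^\Lambda$. The number of steps is therefore
$$T=O(\Lambda/\gamma)=\sqrt N\,\mathrm{poly}(\Lambda),$$
and $T<2^J$ if $C$ is large enough.

**The model.** Block $i$ holds an *anchor* $a_i$ and an *error* $e_i(\tau)$, both initially zero. Let $H_i=\nabla^2\phi_i(a_i)$. The iterate $z(\tau)$ is the minimizer of
$$\langle c_\tau,z\rangle+\sum_i\Big(\langle\nabla\phi_i(a_i)+e_i(\tau),\Pi_iz-a_i\rangle+\tfrac12\|\Pi_iz-a_i\|_{a_i}^2\Big).\tag{1}$$
Write $u_i(\tau)=\Pi_iz(\tau)$. The optimality condition is
$$c_\tau+\sum_i\Pi_i^\top g_i=0,\qquad g_i:=\nabla\phi_i(a_i)+e_i(\tau)+H_i(u_i(\tau)-a_i).\tag{2}$$
In particular, $z(0)=0$.

**Refreshes.** Let $2^{\ell(\tau)}$ be the largest power of two dividing $\tau\ge1$. To *refresh* block $i$ at time $\tau$, compute $g_i$ and then set
$$a_i\gets u_i(\tau),\qquad e_i(\tau)\gets g_i-\nabla\phi_i(u_i(\tau)).$$
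This changes neither $g_i$ nor $z(\tau)$. Unless the block is refreshed again, its error decreases linearly to zero at time $\tau+2^{\ell(\tau)}$, where it *expires* and stays zero.

At time $\tau=1,\dots,T$, we first move to $z(\tau)$. We then refresh block $i$ if there is a $j\in\{0,\dots,\ell(\tau)\}$ such that the block had no refresh strictly between $\tau-2^j$ and $\tau$, and
$$\|u_i(\tau)-u_i(\tau-2^j)\|_{a_i}>\alpha.\tag{3}$$

### 5.3 Analysis of the Iterates

**Lemma 5.3.** The following hold at every time $1\le\tau\le T$. Items 1 and 2 use the anchors before the refreshes at time $\tau$.

1. $\sum_i\|u_i(\tau)-u_i(\tau-1)\|_{a_i}^2\le\alpha^2$.
2. $\|u_i(\tau)-a_i\|_{a_i}\le\beta$ for all $i$. In particular, $z(\tau)$ is strictly feasible.
3. At most $2\cdot4^{\ell(\tau)}$ blocks are refreshed.
4. Every error satisfies $\|e_i\|_{a_i}^*\le2J\beta^2$.

*Proof.* We use induction on $\tau$.

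*Item 1.* Let $H=\sum_i\Pi_i^\top H_i\Pi_i$. Subtracting (2) at consecutive times shows that the square root of the left side equals
$$\Big\|c_\tau-c_{\tau-1}+\sum_i\Pi_i^\top\big(e_i(\tau)-e_i(\tau-1)\big)\Big\|_{H^{-1}}.$$
By Cauchy–Schwarz, any vectors $y_i$ satisfy
$$\Big\|\sum_i\Pi_i^\top y_i\Big\|_{H^{-1}}^2\le\sum_i(\|y_i\|_{a_i}^*)^2.\tag{4}$$

At time $\tau-1$ we have $\|g_i\|_{a_i}^*\le\sqrt\Lambda+2J\beta^2+\beta\le2\sqrt\Lambda$. By (2) and (4), $\|c_{\tau-1}\|_{H^{-1}}\le2\sqrt{N\Lambda}$. Scaling the objective by $1\pm\gamma$ therefore contributes at most $\alpha/2$.

The unit ellipsoid of $H_i$ about $a_i$ lies in $\mathcal K_i$, so $H\succeq2^{-2\Lambda}I$. Hence the one step that switches objectives also contributes at most $\alpha/2$.

Now consider the errors that are decreasing during this step. Those created at a time $\sigma$ with $\ell(\sigma)=j$ all come from the same $\sigma$. There are at most $2\cdot4^j$ of them, and each changes by at most $2J\beta^2/2^j$. Summing over $j<J$ in (4), their contribution is at most
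$$\sqrt{2J}\cdot2J\beta^2\le26J^{3.5}\alpha^2\le\alpha/2.$$

*Item 2.* Let $\sigma<\tau$ be the last refresh time of block $i$, or $0$ if there is none. Then $a_i=u_i(\sigma)$. Split $[\sigma,\tau-1]$ into at most $2J$ dyadic intervals. The test (3) failed on each of them, so each contributes displacement at most $\alpha$. The last step contributes at most $\alpha$ by item 1. The total is at most $\beta$.

*Item 3.* Fix $j\le\ell(\tau)$. The blocks with no refresh strictly inside $[\tau-2^j,\tau]$ use one anchor throughout these $2^j$ steps. Item 1 and the triangle inequality give, for the sum over these blocks,
$$\sum_i\|u_i(\tau)-u_i(\tau-2^j)\|_{a_i}^2\le4^j\alpha^2.\tag{5}$$
So at most $4^j$ of them satisfy (3). Now sum over $j$.

*Item 4.* By item 2 and Lemma 4.1(1), a refresh turns an error of norm $e$ into one of norm at most $(e+\beta^2/(1-\beta))/(1-\beta)$. Suppose the old error is nonzero and was created at time $\sigma$. Then $\sigma<\tau<\sigma+2^{\ell(\sigma)}$, so $\ell(\tau)<\ell(\sigma)$. A block thus has at most $J$ consecutive refreshes before its error returns to zero. The norm is at most $J\beta^2(1-\beta)^{-J-1}\le2J\beta^2$. ∎

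### 5.4 Maintaining the Iterates

**Lemma 5.4.** All $T$ steps can be carried out, and $z(T)$ output, in time $N\cdot\mathrm{poly}(\Lambda)$.

*Proof.* Write $c_\tau=s_\tau c_0+t_\tau c$ and $\theta(\tau)=(1,\tau,s_\tau,t_\tau)$. Assign each coordinate's share of $\langle c_\tau,z\rangle$ to the first block containing it. The term of block $i$ in (1) is then a quadratic form in $(\Pi_iz,\theta)$. This form changes only at an *event*, meaning a refresh or an expiry. We process the events of time $\tau$ after moving to $z(\tau)$. They do not change $z(\tau)$.

**Stored data.** Build a balanced binary tree whose leaves are the blocks, in order. The *boundary* $\partial v$ of a node $v$ consists of the coordinates that occur both in a block below $v$ and in some other block. Each occurs in the first or last block below $v$, so $|\partial v|\le2\Lambda$.

Fix $(z_{\partial v},\theta)$, and minimize the sum of the terms below $v$ over their other coordinates. Every $H_i$ is positive definite, so the minimizer is unique and linear in $(z_{\partial v},\theta)$. As functions of $(z_{\partial v},\theta)$, node $v$ stores:

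- the minimum value, a quadratic form;
- the linear map giving the children's boundary coordinates, or the whole block if $v$ is a leaf;
- the quadratic form $Q_v=\sum_{i\text{ below }v}\|\Pi_iz\|_{a_i}^2$, evaluated at the minimizer.

The first two come from adding the children's minimum values and taking a Schur complement. The third comes from substituting the linear map into the children's forms $Q$. An event requires recomputing one path to the root, at cost $\mathrm{poly}(\Lambda)$.

We keep all versions with timestamps. The root has no boundary, so a walk from the root computes any $u_i(\sigma)$ or $z_{\partial v}(\sigma)$, for a current or past time $\sigma$, in time $\mathrm{poly}(\Lambda)$.

**Finding the blocks that satisfy (3).** Consider a window $[\sigma,\tau]$ with $\sigma=\tau-2^j$ and $j\le\ell(\tau)$. If $4^j\ge N$, test every block.

Otherwise, mark each block with an event strictly inside the window, together with its ancestors. By Lemma 5.3(3), the number of refreshes strictly inside is at most
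$$\sum_{l<j}2^{j-1-l}\cdot2\cdot4^l\le4^j.$$
Dyadic intervals are nested or have disjoint interiors, so each expiry strictly inside comes from one of these refreshes. Thus $O(4^j\Lambda)$ nodes are marked.

Below an unmarked node $v$, the stored maps are the same at both ends of the window. By linearity,
$$Q_v\big(z_{\partial v}(\tau)-z_{\partial v}(\sigma),\ \theta(\tau)-\theta(\sigma)\big)=\sum_{i\text{ below }v}\|u_i(\tau)-u_i(\sigma)\|_{a_i}^2.$$
Search from the root, entering a node only if it is marked or this quantity exceeds $\alpha^2$. The search reaches every block satisfying (3), and we test the leaves reached directly. By (5), it enters at most $4^j$ unmarked nodes at each depth.

**Total time.** A window of length $2^j$, including the refreshes it triggers and their expiries, costs
$$\min\{4^j,N\}\,\mathrm{poly}(\Lambda)\le2^j\sqrt N\,\mathrm{poly}(\Lambda).$$
There are at most $T/2^j$ such windows for each $j<J$. The total is $T\sqrt N\,\mathrm{poly}(\Lambda)=N\,\mathrm{poly}(\Lambda)$. ∎

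### 5.5 Proof of Main Statement

*Proof of Theorem 5.2.* Lemma 5.3 gives feasibility, and Lemma 5.4 gives the time. Write $u_i=u_i(T)$. By Lemma 5.3 and Lemma 4.1(1), $\|g_i-\nabla\phi_i(u_i)\|_{u_i}^*\le1$. For any feasible $z^*$, equation (2) and Lemma 4.1(3) give
$$t\langle c,z(T)-z^*\rangle=\sum_i\langle g_i,\Pi_iz^*-u_i\rangle\le N(2\Lambda+2).$$
The final value of $t$ makes the gap at most $2^{-\Lambda}$. ∎

## 6 Algorithm for Polynomial Programs

Section 6.1 states the general theorem. Section 6.2 compresses the two kernels we need, Section 6.3 chooses the interpolation nodes, and Section 6.4 completes the reduction to a path program.

### 6.1 Main Statement

**Definition 6.1 (Polynomial program).** A *polynomial program of size $(n,\Lambda)$* has nodes $x_1<\dots<x_n$ in $[-1,1]$ with gaps at least $2^{-\Lambda}$, and scalings $W_i=e^{\psi_i}$ with $|\psi_i|\le2^\Lambda$. The indices are partitioned into consecutive runs $I_1,\dots,I_N$.

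The unknowns are a polynomial $p$ of degree less than $k$ with values in $\mathbb R$ or $\mathbb R^2$, a shared vector $y_0$, and private vectors $y_1,\dots,y_N$. Put $v_i=W_ip(x_i)$. We minimize a linear function of $(v,y)$, with coefficient norm at most $2^\Lambda$, subject to
$$(v_{I_g},y_0,y_g)\in\mathcal K_g\qquad(g\in[N]),$$
where each $\mathcal K_g$ is $\Lambda$-tame.

**Theorem 6.2.** For every $k\ge1$, a deterministic algorithm finds a feasible $(p,y)$ whose objective is within $2^{-\Lambda}$ of the optimum, in time $n\cdot\mathrm{poly}(\Lambda)$.

### 6.2 Low-Rank Forms of the Cauchy and Logarithmic Kernels

**Lemma 6.3 (see [BM10]).** Let $\delta,\eta\in(0,1/2]$ and $L=\log(1/(\delta\eta))$. There are explicit $h=\Theta(1/L)$ and $\lambda_1,\dots,\lambda_r\in(0,e^{O(L)}]$, with $r=O(L^2)$, such that
$$\Big|\frac1t-h\sum_l\lambda_le^{-\lambda_lt}\Big|\le\eta\qquad(\delta\le t\le2).\tag{6}$$
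The kernel $\kappa(t)=h\sum_le^{-\lambda_l|t|}$ satisfies $\kappa(0)=O(L)$ and, with $C_0=\log2+\kappa(2)$,
$$\big|\log|t|-(C_0-\kappa(t))\big|\le2\eta\qquad(\delta\le|t|\le2).\tag{7}$$

*Proof.* The Fourier transform of $u\mapsto e^u\exp(-te^u)$ at frequency $y$ is $\Gamma(1-\mathrm iy)t^{-1+\mathrm iy}$. Also $|\Gamma(1-\mathrm iy)|^2=\pi y/\sinh(\pi y)$. For $h\le1$, Poisson summation gives
$$h\sum_{j\in\mathbb Z}e^{jh}\exp(-te^{jh})=\frac{1+O(e^{-1/h})}{t}.$$
Take $h=1/(CL)$ for a large constant $C$, and keep the exponents $\lambda=e^{jh}$ with $|jh|\le CL$. Since $\lambda e^{-\lambda t}\le\min\{\lambda,2/(\lambda t^2)\}$, the omitted terms total $O(e^{-CL}/\delta^2)$. This proves (6). Integrating it from $|t|$ to $2$ proves (7). ∎

Let $\rho_{i,l}=e^{-\lambda_l(x_{i+1}-x_i)}$, with $\rho_{0,l}=\rho_{n,l}=0$. For $\mu\in\mathbb R^n$, define its *states*
$$\sigma^+_{i,l}=\sum_{j\le i}e^{-\lambda_l(x_i-x_j)}\mu_j,\qquad\sigma^-_{i,l}=\sum_{j\ge i}e^{-\lambda_l(x_j-x_i)}\mu_j.$$
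They are determined by the recurrences
$$\sigma^+_{i,l}=\rho_{i-1,l}\,\sigma^+_{i-1,l}+\mu_i,\qquad\sigma^-_{i,l}=\rho_{i,l}\,\sigma^-_{i+1,l}+\mu_i.\tag{8}$$
Since $0\le\rho_{i,l}\le1$, numbers that satisfy (8) to within $\eta'$ differ from the true states by at most $n\eta'$.

We also have
$$\sum_{i,j}\kappa(x_i-x_j)\mu_i\mu_j=h\sum_{i,l}(1-\rho_{i,l}^2)(\sigma^+_{i,l})^2.\tag{9}$$
To see this, write
$$e^{-\lambda|x-x'|}=2\lambda\int_{\max(x,x')}^\infty e^{-\lambda(t-x)}e^{-\lambda(t-x')}\,dt,$$
sum over pairs of nodes, and split the integral at the nodes.

### 6.3 Choosing the Interpolation Nodes

For $S\subseteq[n]$, define $D_i=W_i\prod_{j\in S\setminus\{i\}}(x_i-x_j)$.

**Lemma 6.4.** Let $1\le k<n$. In time $n\cdot\mathrm{poly}(\Lambda)$, we can find a set $S$ of size $k$ such that $|D_i/D_j|\le2^{O(\Lambda)}$ for all $i\notin S$ and $j\in S$.

*Proof.* Apply Lemma 6.3 with $\delta=2^{-\Lambda}$ and $\eta=1/n$. The separation gives $n\le2^{\Lambda+2}$, so $\kappa(0)=O(\Lambda)$.

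**Step 1: a one-class SVM.** We minimize
$$F(\mu)=\frac12\sum_{i,j}\kappa(x_i-x_j)\mu_i\mu_j-\sum_i\psi_i\mu_i\quad\text{over}\quad\mu\in[0,1]^n,\ \ \sum_i\mu_i=k.$$
Write $\mu_i=M_i-M_{i-1}$, with constants $M_0=0$ and $M_n=k$. Block $i$ has the variables among $M_{i-1},M_i,\sigma^+_{i-1,\cdot},\sigma^+_{i,\cdot}$, and a scalar $y_i$. It imposes:

- $0\le\mu_i\le1$;
- the first recurrence in (8), to within $\eta'$;
- $y_i\ge\frac h2\sum_l(1-\rho_{i,l}^2)(\sigma^+_{i,l})^2$.

Add a box of radius $2^{O(\Lambda)}$ that contains, with margin at least $2$, all prefix sums, exact states and tight values of $y_i$. The objective is $\sum_i(y_i-\psi_i\mu_i)$.

As the starting point, take $\mu_i=k/n$, exact states, and each $y_i$ one above its lower bound. For $\eta'=2^{-C\Lambda}$, this is a path program of size $(n,\mathrm{poly}(\Lambda))$. The tolerance changes the right side of (9) by $O(\kappa(0)n^3\eta')$. If $C$ is large, Theorem 5.2 therefore gives a feasible $\mu$ with $F(\mu)\le\min F+1/n$.

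**Step 2: rounding.** The numbers $M_0,\dots,M_n$ take at most $n$ values modulo $1$. Let $o$ be the midpoint of a largest gap between these values on the circle $\mathbb R/\mathbb Z$. Then $o+\mathbb Z$ is at distance at least $1/(2n)$ from every $M_i$. Define
$$S=\{i:(M_{i-1},M_i]\text{ meets }o+\mathbb Z\}.$$
Each of these intervals contains at most one point of $o+\mathbb Z$, so $|S|=k$. The choice of $o$ gives $\mu_j\ge1/n$ for $j\in S$, and $\mu_i\le1-1/n$ for $i\notin S$.

Every run $I$ of consecutive indices satisfies $\big||S\cap I|-\sum_{j\in I}\mu_j\big|\le1$. For fixed $i$, the function $j\mapsto\kappa(x_i-x_j)$ takes values in $[0,\kappa(0)]$, and its superlevel sets are runs. Integrating over the levels gives
$$\Big|\sum_{j\in S}\kappa(x_i-x_j)-\sum_j\kappa(x_i-x_j)\mu_j\Big|\le\kappa(0).\tag{10}$$

**Step 3: comparing potentials.** Let
$$U_i=-\partial_iF(\mu)=\psi_i-\sum_j\kappa(x_i-x_j)\mu_j.$$
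For $i\notin S$ and $j\in S$, moving mass $1/n$ from $j$ to $i$ preserves feasibility. It changes $F$ by at most $(U_j-U_i)/n+\kappa(0)/n^2$. This change is at least $-1/n$, so
$$U_i-U_j\le1+\kappa(0).$$

By (7) and (10), every $i\in[n]$ satisfies
$$\log|D_i|=U_i+kC_0+O(1+\kappa(0)).$$
Here the errors from (7) total at most $2$. For $i\in S$, the omitted diagonal term is $C_0-\kappa(0)$, which the error term absorbs. Subtracting gives $\log|D_i|-\log|D_j|\le O(\Lambda)$ for $i\notin S$ and $j\in S$. ∎

### 6.4 Proof of Main Statement

*Proof of Theorem 6.2.* If $k\ge n$, every vector $v$ is attained, so we apply Theorem 5.2 directly and interpolate. Assume $k<n$. We treat scalar $p$. For values in $\mathbb R^2$, each coordinate gets its own copy of the states below.

Take $S$ from Lemma 6.4. Compute all $D_i$ by evaluating $\prod_{j\in S}(x-x_j)$ and its derivative at the nodes. Let $\Omega=\min_{j\in S}|D_j|$, and put
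$$A_i=D_i/\Omega\ \ (i\notin S),\qquad B_j=\Omega/D_j\ \ (j\in S),\qquad B_j=0\ \ (j\notin S).$$
Then $|B_j|\le1$ and $|A_i|\le A$, for some $1\le A\le2^{O(\Lambda)}$. By Lagrange's formula, $v$ comes from a polynomial of degree less than $k$ exactly when
$$v_i=A_i\sum_{j\in S}\frac{B_jv_j}{x_i-x_j}\qquad(i\notin S).\tag{11}$$

**The path program.** Let $\xi=2^{-8\Lambda}$. Apply Lemma 6.3 again, now with $\delta=2^{-\Lambda}$ and $\eta=\xi/(An2^\Lambda)$. Put
$$\eta'=\frac{\xi}{2nA(1+h\sum_l\lambda_l)}.$$
The variables are $v$, $y$ and states $\sigma^\pm$. We keep the objective and the constraints $\mathcal K_g$. In place of (11), we impose:

- the recurrences (8) for $\mu_j=B_jv_j$, to within $\eta'$;
- $\big|v_i-A_ih\sum_l\lambda_l(\sigma^+_{i,l}-\sigma^-_{i,l})\big|\le\xi$ for all $i\notin S$;
- $|\sigma^\pm_{i,l}|\le2n2^\Lambda$.

Block $g$ consists of $v_{I_g},y_0,y_g$ and the states whose index is in or adjacent to $I_g$. Every variable occurs in consecutive blocks. The new constraints have coefficients at most $2^{O(\Lambda)}$ and slack at least $2^{-O(\Lambda)}$ at the origin. So this is a path program of size $(N,\mathrm{poly}(\Lambda))$.

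**Comparison of the programs.** In both programs, $|v_i|\le2^\Lambda$. By (6), replacing the Cauchy kernel in (11) with the exponential sum changes the right side by at most $An2^\Lambda\eta=\xi$. Every feasible point of the polynomial program, with its exact states, is therefore feasible for the path program. Theorem 5.2 returns $(v,y,\sigma)$ whose objective exceeds the optimum of the polynomial program by at most $2^{-\Lambda-1}$.

Let $\widehat v$ satisfy (11) and agree with $v$ on $S$. The second constraint, the errors in the states, and the error in the kernel each contribute at most $\xi$ to $|\widehat v_i-v_i|$. Thus $\|\widehat v-v\|_\infty\le3\xi$.

**Exact feasibility.** Let $s=2^{-5\Lambda}$. We output $(1-s)(\widehat v,y)$, recovering the polynomial by interpolation on $S$. On block $g$, this point equals
$$(1-s)(v_{I_g},y_0,y_g)+s\Big(\tfrac{1-s}{s}(\widehat v-v)_{I_g},\,0,\,0\Big).$$
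The second point has norm at most $3\xi\sqrt\Lambda/s\le2^{-\Lambda}$, so it lies in $\mathcal K_g$. The output is feasible by convexity.

Finally, $\|(v,y)\|_2\le\sqrt N2^\Lambda\le2^{2\Lambda}$. The objective therefore changes by at most $s2^{3\Lambda}+3\xi\sqrt{2n}\,2^\Lambda\le2^{-\Lambda-1}$. ∎

## 7 Minimax Approximation and Trigonometric Programs

Sections 7.1 and 7.2 express a uniform bound through small local constraints. Sections 7.3 and 7.4 prove the theorems of the introduction.

### 7.1 Panels

For an interval $J$, let $p_J$ be the interpolant of $p$ at the $q$ Chebyshev points of the first kind in $J$. These points are at distance $\Omega(|J|/q^2)$ from each other and from the ends of $J$. Their Lebesgue constant is at most $q$.

Suppose $p$ is entire, and $|p|\le M$ on the complex disk of radius $|J|$ about the midpoint of $J$. Its Taylor polynomial of degree $q-1$ has error at most $2^{1-q}M$ on $J$. Hence
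$$\|p-p_J\|_J\le(q+1)2^{1-q}M.\tag{12}$$

**Lemma 7.1.** The interval pieces in Definition 1.1 can be cut into at most $m+bk$ *panels*, each of length at least $\delta/(2k^2)$, with the following property. For every panel $J$ in a band $I$, and every $p$ of degree at most $k$,
$$\|p-p_J\|_J=O(q2^{-q})\,\|p\|_I.$$

*Proof.* Rescale the band to $[-1,1]$. Cut each piece at the points $\cos(\pi j/k)$ that lie in it at distance at least $1/k^2$ from both of its ends. Consecutive points $\cos(\pi j/k)$ are at least $2/k^2$ apart. The bounds on the number and length of the panels follow.

Let $J$ have midpoint $x$, and put $u=1-|x|$. After trimming $1/k^2$ from both ends of $J$, no point $\cos(\pi j/k)$ remains in its interior. Hence
$$|J|\le\frac\pi k\Big(\sqrt{1-x^2}+\frac\pi k\Big)+\frac2{k^2}=O\Big(\frac{\sqrt u}k+\frac1{k^2}\Big).$$

We claim that $|z-1|+|z+1|\le2+O(1/k^2)$ whenever $|z-x|\le|J|$. Fix a large constant $C$. If $u\le C/k^2$, then $|J|=O(1/k^2)$, and the triangle inequality proves the claim. Otherwise $|J|\le u/2$ and $|J|^2=O(u/k^2)$. Then $1-|\mathrm{Re}\,z|\ge u/2$, so
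$$|z\pm1|\le1\pm\mathrm{Re}\,z+|J|^2/u,$$
which also proves the claim.

The disk thus lies in a Bernstein ellipse with parameter $\varrho=1+O(1/k)$. Bernstein's inequality gives $|p(z)|\le\varrho^k\|p\|_I=O(\|p\|_I)$ on that ellipse. Apply (12). ∎

### 7.2 A Semidefinite Description of Local Bounds

The following is a standard description (see [Nes00]), with the quantitative details that we need. Let
$$\mathsf c(\vartheta)=(\cos j\vartheta)_{j=0}^d,\qquad\mathsf s(\vartheta)=(\sin j\vartheta)_{j=1}^d.$$
A polynomial $u$ of degree at most $d$ on $[-1,1]$, with values in $\mathbb R$ or $\mathbb R^2$, can be written as $u(\cos\vartheta)=U^\top\mathsf c(\vartheta)$. For symmetric matrices $G_0,G_1$, put $\mathcal G=\mathsf c^\top G_0\mathsf c+\mathsf s^\top G_1\mathsf s$. Consider the constraints
$$\begin{pmatrix}G_0&U\\U^\top&tI\end{pmatrix}\succeq0,\qquad G_1\succeq0,\qquad\big|[\mathcal G-t]_j\big|\le\frac{\zeta}{2d+1}\quad(0\le j\le2d),\tag{13}$$
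where $[\cdot]_j$ is the coefficient of $\cos j\vartheta$.

**Lemma 7.2.**

1. If (13) holds, then $|u|\le t+\zeta$ on $[-1,1]$.
2. If $|u|\le t$ on $[-1,1]$, then (13) holds for some $G_0,G_1$ of total trace at most $2t$.
3. Suppose $t\ge1$ and $\|U\|\le t/(2d+2)$. Take both $G_0$ and $G_1$ to be $\frac{t}{d+1}I$. Then $\mathcal G=t$, and the matrix inequalities have slack at least $1/(2d+2)$.

*Proof.* The case $t=0$ is immediate, so let $t>0$. The first inequality in (13) says $G_0\succeq UU^\top/t$. Thus $|u|^2/t\le\mathcal G\le t+\zeta$, which proves item 1.

For item 2, apply the Fejér–Riesz theorem to the nonnegative cosine polynomial $t-|u|^2/t$. It equals $(a^\top\mathsf c)^2+(a'^\top\mathsf s)^2$ for some real vectors $a,a'$. Take $G_0=aa^\top+UU^\top/t$ and $G_1=a'a'^\top$. Then $\mathcal G=t$. Averaging over $\vartheta$ gives $t\ge(\mathrm{tr}\,G_0+\mathrm{tr}\,G_1)/2$.

Item 3 follows from $|\mathsf c|^2+|\mathsf s|^2=d+1$ and the bound on $\|U\|$. ∎

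### 7.3 Proof of Theorem 1.2

Choose $q=O(\log(1/(\delta\epsilon)))$ so that the factor $O(q2^{-q})$ in Lemma 7.1 is at most $\epsilon\delta/(16q)$. Put $d=\max\{q,D\}$ and $\zeta=\epsilon/4$.

We form a polynomial program with degree bound $k+1$ and $W_i=1$. Each isolated point is one run. The $q$ Chebyshev points of each panel form one run. We minimize a shared scalar $t$ subject to:

- $w_j|v_i-f_j(x_i)|\le t$ at each isolated point $E_j=\{x_i\}$;
- on each panel $J\subseteq E_j$, the constraints (13) with bound $t/w_j$, where $u$ is $p_J-f_j$ rescaled to $[-1,1]$ and $G_0,G_1$ are private variables;
- $|v_i|\le2/\delta$ and $|t|\le8(d+1)$, and the bound $16(d+1)/\delta$ on the absolute entries of $G_0,G_1$.

The Chebyshev coefficients of $p_J-f_j$ are affine functions of the values on the run, with coefficients of size $O(1)$. At $p=0$, their Euclidean norm is at most $\sqrt2$. Lemma 7.2(3) therefore gives a starting point with $p=0$ and $t=4(d+1)$. After translating $t$ and the matrices, the program has size $(n,\Lambda)$ with
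$$n\le(m+bk)q,\qquad\Lambda=\mathrm{poly}\big(D,\log(k/(\delta\epsilon))\big).$$
We take $\Lambda$ large enough that $2^{-\Lambda}\le\epsilon/4$.

Suppose $p$ is bounded by $2/\delta$ at the nodes. On each band, Lemma 7.1 and the Lebesgue constant give $\|p\|_I\le2q/\delta+\|p\|_I/2$. Thus $\|p\|_I\le4q/\delta$, and
$$\|p-p_J\|_J\le\epsilon/4\quad\text{on every panel}.\tag{14}$$

The zero polynomial shows that $\mathrm{OPT}\le1$. An optimal polynomial is therefore bounded by $1+1/\delta\le2/\delta$ on $E$. By (14) and Lemma 7.2(2), it is feasible with $t=\mathrm{OPT}+\epsilon/4$.

Theorem 6.2 returns a feasible $p$ with $t\le\mathrm{OPT}+\epsilon/2$, in the claimed time. By Lemma 7.2(1) and (14), its weighted error on $E$ is at most $t+\zeta+\epsilon/4\le\mathrm{OPT}+\epsilon$. ∎

### 7.4 Proof of Theorem 1.3

**The nodes.** Cut $[-\pi,\pi]$ into $N=2k+1$ equal panels. Let $\theta_i$ range over their Chebyshev points, with one run per panel. Bernstein's inequality $|P_c(z)|\le e^{k|\mathrm{Im}\,z|}\|P_c\|_\infty$ and (12) give
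$$\|P_c-(P_c)_J\|_J\le\zeta\|P_c\|_\infty\tag{15}$$
for $q=O(\log(1/\zeta))$. We take $\zeta$ to be a small constant times $\epsilon^2/R$.

Let $Z=1+\max_i|\tan(\theta_i/2)|=O(kq^2)$. The functions $P_c$ are exactly the functions
$$\cos^{2k}(\theta/2)\,p\big(\tan(\theta/2)/Z\big),$$
where $p$ is a complex polynomial of degree at most $2k$. So we identify $\mathbb C$ with $\mathbb R^2$, and take $x_i=\tan(\theta_i/2)/Z$ and $W_i=\cos^{2k}(\theta_i/2)$. The gaps are at least $1/\mathrm{poly}(k,q)$, and $|\log W_i|\le\mathrm{poly}(k,q)$, as Definition 6.1 requires.

**The constraints.** On each panel, impose (13) for $(P_c)_J$ with $d=q$ and $t=1$. Add a box of radius $4$ on the values and the matrix entries. Lemma 7.2(3) gives a starting point with $c=0$. By (15) and Lemma 7.2, the feasible set of vectors $c$ contains $(1-\zeta)\mathcal B$ and lies in $(1+3\zeta)\mathcal B$.

**The objectives.** The first nodes of the panels form an equispaced set $\Theta$ of $N$ points. Hence
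$$\|c-f\|_2^2=\frac1N\sum_{\theta\in\Theta}|P_c(\theta)-P_f(\theta)|^2,$$
and $\mathrm{Re}\langle f,c\rangle$ is likewise linear in the values on $\Theta$. Fast Fourier transforms convert between coefficients and these values. For the quadratic objective, each panel gets a private epigraph variable, bounded by $\mathrm{poly}(k,R)$ and started one above its lower bound.

In both cases, we have a polynomial program of size $(Nq,\mathrm{polylog}(kR/\epsilon))$. Solve it to accuracy $\zeta$, and divide the result by $1+3\zeta$ to obtain $c\in\mathcal B$. The set $\mathcal B$ lies in the Euclidean unit ball, and both objectives are $O(R)$-Lipschitz on the ball of radius $2$. So $c$ is optimal over $\mathcal B$ up to $O(\zeta R)\le\epsilon^2$. This proves the first item. For the second, the projection $c^*$ satisfies
$$\|c-c^*\|_2^2\le\|c-f\|_2^2-\|c^*-f\|_2^2\le\epsilon^2.$$

**The cone.** Suppose $P_f$ is real. Let $M=\sqrt N R$ and
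$$\mathcal B'=\{c:|P_c-M|\le M\text{ everywhere}\}.$$
The projection of $f$ onto the cone $\mathcal N$ has norm at most $R$. Its polynomial takes values in $[0,M]$, so it lies in $\mathcal B'$.

Conjugating $P_c$ is an isometry that preserves $\mathcal B'$ and fixes $f$. The projection of $f$ onto $\mathcal B'$ therefore has a real polynomial, and so lies in $\mathcal N$. Hence the two projections coincide. Since $\mathcal B'$ is a translate of $M\mathcal B$, the third item follows from the second with accuracy $\epsilon/M$. ∎
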